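# Almost all lattices in a genus have no symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the class number of a genus of positive definite lattices of rank at least three is asymptotic to twice its mass. The result is uniform in the rank, the totally real base field and the local structure of the genus. In large rank we obtain the optimal exponent in the error term. In particular, we obtain an asymptotic formula for the number of unimodular lattices of rank $n$.

## 1. Introduction

Let $F$ be a totally real field of degree $d$, discriminant $D$ and class number $h_F$, and put $\delta=D^{1/d}$. Let $L$ be an $\mathcal O_F$-lattice on a totally positive definite quadratic space $V$ of dimension $n\ge3$. Write $h$ for the number of isometry classes $[M]$ in its genus, and
$$m=\sum_{[M]}|O(M)|^{-1}$$
for its mass. Call $M$ *symmetric* if $O(M)\neq\{\pm1\}$, and let $h_{\rm sym}$ be the number of symmetric classes. Then $0\le h-2m\le h_{\rm sym}$.

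Siegel's formula evaluates $m$. The problem is whether it also gives the number of lattices, that is, whether almost all classes in a large genus have group $\{\pm1\}$. See [Sc] for a survey.

**Previous results.**

- Pfeuffer [Pf] proved that, up to scaling, only finitely many genera of rank at least 3 over all totally real fields have class number below a given bound.
- Biermann [Bi] proved $h_{\rm sym}/h\to0$ for $F=\mathbb Q$ and **fixed rank**, as the determinant of a primitive form grows.
- Bannai [Ba] proved that symmetric unimodular $\mathbb Z$-lattices carry a vanishing proportion of the **mass** as $n\to\infty$. This does not control their number, since a symmetric class can have weight $1/(2^nn!)$.
- In growing rank, recent work such as [PVYY] bounds $h$ by the mass times the largest order of a finite linear group. This loses a factor of at least $n!$.
- Frączyk, Hurtado and Raimbault [FHR] proved a related statement, Benjamini–Schramm convergence, for arithmetic quotients of a fixed noncompact Lie group.

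To my knowledge, $h\sim2m$ was open even for unimodular $\mathbb Z$-lattices. We prove it in general.

**Theorem A.** *For every $\varepsilon>0$ there is $h_0(\varepsilon)$ such that every positive definite genus of rank $n\ge3$, over any totally real field, with $h>h_0(\varepsilon)$ satisfies $h_{\rm sym}<\varepsilon h$. Hence $h/2m\to1$ as $h\to\infty$.*

**Theorem B.** *Put $P=n^dD$. For every $\varepsilon>0$ there is $n_0(\varepsilon)$ such that every genus of rank $n\ge n_0(\varepsilon)$, over any totally real field, satisfies*
$$h_{\rm sym}\le m\,P^{-(1/2-\varepsilon)n}.$$
*All but at most $mP^{-(1-\varepsilon)n}$ symmetric classes contain exactly one reflection $\tau$, and have group $\{\pm1,\pm\tau\}$ if $n$ is even.*

**Corollary C.** *The number of odd positive definite unimodular $\mathbb Z$-lattices of rank $n$ is $2m(\mathbb Z^n)\bigl(1+O_\varepsilon(n^{-(1/2-\varepsilon)n})\bigr)$. For $8\mid n$, the number of even ones is*
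$$\Bigl(\frac{2|B_{n/2}|}{n}+1+O_\varepsilon\bigl(n^{-(1/2-\varepsilon)n}\bigr)\Bigr)\prod_{j=1}^{n/2-1}\frac{|B_{2j}|}{4j},$$
*where the $B_j$ are the Bernoulli numbers. In particular, the exponent $1/2$ in Theorem B is optimal.*

**Method.** We use the principle by which Kat [Ka] counts fullerenes and determines their generic symmetry. One marks a symmetry, weights the marked object by the reciprocal of its stabilizer, and evaluates the result as the mass of a smaller group. For individual genera such masses go back to Eichler; see also [Ch].

The new work is in making the estimates uniform. At wild primes we replace local densities by a $p$-adic Crofton inequality, in the spirit of [Oe, KL]. Fields of growing degree and bounded root discriminant require a dichotomy. If there are few small primes, the result follows from Zimmert's bound and the inequality $16\pi<50.7$. If there are many, we use a product-formula argument, inspired by [BZ] and by the arithmetic Margulis lemma of Frączyk, Hurtado and Raimbault.

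Throughout, $C$ denotes an absolute constant that may change from line to line. Subscripts indicate dependence on parameters.

## 2. Marked symmetries

Let $G=O(V)$. For a finite place $v$, let $q_v$ be its norm, $\varpi$ a uniformizer, and $K_v=O(L_v)$. Absolute values are normalized so that the product formula holds.

Take a Jordan splitting $L_v=\perp_jL_j$, with $L_j$ being $\varpi^j$-modular. The *width* $w_v$ is the difference between the largest and smallest $j$ with $L_j\ne0$.

Call $\gamma\ne\pm1$ in $G(F)$ *basic* if $\gamma^\ell=1$ for an odd prime $\ell$, or if $\gamma^2=\pm1$, in which case we put $\ell=2$. Every symmetric $M$ has a basic automorphism: lift an element of prime order in $O(M)/\{\pm1\}$ and adjust its sign.

The *type* of $\gamma$ is its characteristic polynomial $f$. If $n_\lambda$ are the eigenvalue multiplicities, its *support* is $s=n-\max n_\lambda$. Let $X\subset G$ be the geometric conjugacy class of $\gamma$, which depends only on $f$, and put $N=\dim X$. Then
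$$N\ge\max(2,ns/4),\qquad N\ge s(n-s)\ \text{ if }s<n/2. \tag{1}$$
Indeed, if $s<n/2$, the dominant eigenvalue is $\pm1$ and the centralizer lies in $O_{n-s}\times O_s$. Otherwise $s\ge2$, and
$$2N=\sum_\lambda n_\lambda(n-n_\lambda)-\sum_{\lambda\ne\pm1}n_\lambda\ge n(s-1).$$

Since $[F(\zeta_\ell):F]\le n$, we have $\ell\le nd+1$. If $\ell>n+1$, then $F$ contains a subfield of $\mathbb Q(\zeta_\ell)$ other than $\mathbb Q$, so $\delta\ge\sqrt\ell$. Thus
$$\ell\le2n\delta^2,\qquad\text{and at most }(nd+1)^{s+2}\text{ types have support }s. \tag{2}$$

Weight each isomorphism class of pairs $(M,\gamma)$ of type $f$ by the reciprocal of the order of its automorphism group. The total weight is $mI_f$, where
$$I_f=\frac1m\sum_{[M]}\frac{|O(M)\cap X|}{|O(M)|}.$$
In particular, the classes with an automorphism of type $f$ have mass at most $mI_f$.

**Centralizers.** The space $V$ is the orthogonal sum of the eigenspaces $V_{\pm1}$ and of Hermitian spaces $V_\phi$ over the CM fields $F[x]/(\phi)$, where $\phi$ runs over the nonlinear irreducible factors of $f$. The centralizer of $\gamma$ is
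$$H=O(V_1)\times O(V_{-1})\times\prod_\phi U(V_\phi).$$
It has $2^a$ components, where $a\le2$ is the number of nonzero spaces $V_{\pm1}$.

Locally and globally, the conjugacy class of $\gamma$ is determined by the isometry classes of these spaces. The theorems of Hasse–Minkowski and Landherr therefore give a *Hasse principle*: the $G(F)$-class of $\gamma$ is determined by its $G(F_v)$-classes $\mathcal C_v$ at the finite places.

Let $E_j$ run over the fields $F[x]/(\phi)$, together with $F(\sqrt{-\det V_{\pm1}})$ whenever $\dim V_{\pm1}=2$. These are CM fields, and $\sum[E_j:F]\le n$. Let $\chi_j$ be the quadratic character of $E_j$ over its maximal real subfield $E_j^+$. Put $\mathcal L=\prod_jL(1,\chi_j)$, and let $\mathcal L_v$ be the product of its Euler factors above $v$.

**Measures.** On $\mathfrak g=\mathfrak{so}(V)$ use the form $\beta(\xi,\xi')=-\frac12\operatorname{tr}(\xi\xi')$. Write $\mathfrak g=\mathfrak h\perp\mathfrak m$, with $\mathfrak h=\operatorname{Lie}H$.

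At every place, the densities $|\det\beta|_v^{1/2}$ on $\mathfrak g$, $\mathfrak h$ and $\mathfrak m$ define Haar measures on $G(F_v)$ and $H(F_v)$, and their quotient measure on $\mathcal C_v$. At a finite place, a lattice with Gram determinant $z$ thus has volume $|z|_v^{1/2}$. The classes $\mathcal C_v$ are open in $X(F_v)$, so we obtain an invariant measure $\mu_v$ on $X(F_v)$.

At a real place, $2^{a-1}\mu_v(X(\mathbb R))$ equals $\omega:=\operatorname{vol}(SO(n)/H^\circ)$.

## 3. Local volumes

**Lemma 1.** $\omega\le\min\bigl(4\pi,\ 4\pi e/(n-2)\bigr)^{N/2}$.

*Proof.* The negative of the Killing form is $2(n-2)\beta$. The Ricci tensor of a standard homogeneous space is at least a quarter of this form [Be, 7.89]. Bishop's volume comparison gives
$$\omega\le\operatorname{vol}(S^N)\Bigl(\frac{2(N-1)}{n-2}\Bigr)^{N/2}.$$
Stirling's inequality gives $\operatorname{vol}(S^N)(N-1)^{N/2}\le(2\pi e)^{N/2}$. This proves the second bound, and the first for $n\ge5$.

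For $n=3$ the space is $S^2$, of area $4\pi$. For $n=4$ it is $S^2$, $S^3$ or $S^2\times S^2$, of volume $2\pi$, $2\pi^2$ or $4\pi^2$ respectively. ∎

**Lemma 2.** *Let $v\nmid2\ell$, $q=q_v$ and $w=w_v$.*

*(a) We have $\mu_v(X\cap K_v)\le(1-1/q)^{-n}\bigl(4(w+1)q^{-w/2}\bigr)^s$.*

*(b) Suppose $w=0$. If $a\le1$, at most one class $\mathcal C_v$ meets $K_v$. If $a=2$, such a class is determined by $\det V_1$, whose valuation has the same parity for all such classes. If the class of $\gamma\in X(F)$ meets $K_v$, it does so in one $K_v$-class, all $E_j/F$ are unramified at $v$, and*
$$2^{a-1}\mu_v(\mathcal C_v\cap K_v)\le(1-q^{-2})^{-n}\mathcal L_v.$$

*Proof.* (a) The endomorphisms preserving $L_v$ and its dual form an order containing $K_v$. It consists of the block matrices with
$$x_{ij}\in\varpi^{\max(0,j-i)}\operatorname{Hom}(L_j,L_i). \tag{3}$$
Reducing the diagonal blocks modulo $\varpi$ is a ring homomorphism, with topologically nilpotent kernel $\mathfrak r$. It maps $K_v$ onto $\prod O(\bar L_j)$, and by Hensel's lemma so does its restriction to $\prod O(L_j)$. The kernel $K^+=K_v\cap(1+\mathfrak r)$ is a pro-$p$ group, where $v\mid p$.

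Elements of $X$ have order prime to $p$. By Schur–Zassenhaus, each nonempty fibre of $X\cap K_v\to\prod O(\bar L_j)$ is the $K^+$-orbit of a block diagonal element $\gamma$.

The Cayley transform is a measure-preserving bijection $\mathfrak r\cap\mathfrak g\to K^+$, and likewise for $H$. Since the order of $\gamma$ is a unit,
$$\mathfrak r\cap\mathfrak g=(\mathfrak r\cap\mathfrak h)\perp(\mathfrak r\cap\mathfrak m).$$
So the fibre has the volume of $\mathfrak r\cap\mathfrak m$.

The $j$th diagonal block of $\mathfrak r\cap\mathfrak g$ is $\varpi$ times a unimodular lattice. Its $(i,j)$ part, for $i<j$, is $\varpi^{j-i}$-modular. The fibre therefore has volume
$$q^{-\sum N_j-c/2},\qquad c=\sum_{i<j}(j-i)c_{ij}. \tag{4}$$
Here $N_j$ is the dimension of the class of $\gamma|L_j$, and $c_{ij}$ counts pairs of unequal eigenvalues, one on $L_i$ and one on $L_j$, with multiplicity.

We claim that any split of the eigenvalues into two nonempty parts has at least $s$ unequal pairs across it. As $\gamma$ is not scalar, on one side every eigenvalue differs from some eigenvalue on the other side. Fix $\lambda$ on that side. At least $s$ eigenvalues differ from $\lambda$. Those on the other side pair with $\lambda$, and each one on the same side supplies a pair of its own. This proves the claim. Applying it to the $w$ cuts between consecutive indices gives $c\ge ws$.

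The eigenvalues can be distributed among the blocks in at most $(w+1)^s$ ways, and at most $s$ blocks are nonscalar. In a nonscalar block of rank $r_j$, at most two classes have the given eigenvalues. Each has at most $2(1-1/q)^{-r_j}q^{N_j}$ elements, because a connected reductive group of rank $r$ over $\mathbb F_q$ has between $(1-1/q)^rq^{\dim}$ and $(1+1/q)^rq^{\dim}$ points. Together with (4), this proves (a).

(b) Scale the form so that $L_v$ is unimodular. Then $L_v$ splits into unimodular $\gamma$-isotypic parts, which gives the parity and ramification statements.

By the above, $K_v$-classes in $X\cap K_v$ correspond to classes in $O(\bar L)$. Over a finite field, Hermitian spaces are determined by dimension, and quadratic spaces by dimension and determinant. The total determinant is fixed. This gives the statements about classes.

By (4),
$$2^{a-1}\mu_v(\mathcal C_v\cap K_v)=q^{-N}|SO(\bar L)|/|\bar H^\circ(\mathbb F_q)|.$$
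In the order formulas for finite orthogonal and unitary groups, the factors of degree one contribute $\mathcal L_v$. There are at most $n$ other factors, each contributing at most $(1-q^{-2})^{-1}$. ∎

Put $\Delta=\det(1-\operatorname{Ad}\gamma\mid\mathfrak m)$. It is a nonzero integer of $F$ depending only on $f$. All its conjugates have absolute value at most $2^N$.

**Lemma 3.** *At every finite place, $\mu_v(X\cap K_v)\le4^{ns+1}|\Delta|_v^{-1}$.*

*Proof.* Let $\Lambda=\operatorname{End}(L_v)$ and $\gamma\in X\cap K_v$.

*Step 1: $\beta$ is integral on $\mathfrak m\cap\Lambda$.* Only $v\mid2$ needs an argument. We may assume that $\xi,\xi'\in\mathfrak m\cap\Lambda$ are eigenvectors of $\operatorname{Ad}\gamma$ with eigenvalues $\theta,\theta^{-1}$, where $\theta\ne1$. For $\ell=2$ this is automatic. For odd $\ell$, adjoin $\zeta_\ell$ and use that $\ell$ is a unit.

Over $\bar F_v$, the product $\xi\xi'$ preserves each eigenspace $V_\lambda$ of $\gamma$. Its nonzero eigenvalues there are those of $\xi'\xi$ on $V_{\lambda/\theta}$. By adjunction, they are also those of $\xi\xi'$ on $V_{\theta/\lambda}$.

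If $\lambda=\theta/\lambda$, then $\xi\xi'|V_\lambda$ is a product of two alternating maps $V_\lambda\to V_\lambda^*\to V_\lambda$. For alternating matrices $A,A'$, the polynomial $\det(1-tAA')$ is the square of a Pfaffian.

Thus every nonzero eigenvalue of $\xi\xi'$ has even multiplicity. These eigenvalues are integral, so $\frac12\operatorname{tr}(\xi\xi')$ is integral.

*Step 2: comparison of measures.* Let $\nu$ be the measure on $X\cap K_v$ that gives each tangent lattice $T_\gamma X\cap\Lambda=(\mathfrak m\cap\Lambda)\gamma$ volume one. The orbit map has derivative $\xi\mapsto((1-\operatorname{Ad}\gamma)\xi)\gamma$. Step 1 therefore gives $\mu_v\le|\Delta|_v^{-1}\nu$.

*Step 3: a degree bound.* Use orthonormal coordinates over $\bar F_v$. If $s<n/2$, with dominant eigenvalue $\epsilon$, then $X$ consists of the matrices $\epsilon+Y(\gamma_0-\epsilon)Y^t$. Here $\gamma_0\in O_s$ is fixed, and $Y$ is an $n\times s$ matrix with $Y^tY=1$. Otherwise $X$ consists of the matrices $Y\gamma Y^t$ with $Y\in O_n$.

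In both cases, the preimage of an affine linear section of $X$ is defined by equations of degree at most two in at most $2ns$ variables. By Bézout's inequality it has at most $4^{ns}$ irreducible components. So the section has at most $4^{ns}$ isolated points.

*Step 4: averaging.* For every linear map $\psi:\Lambda\to\mathcal O_v^N$, change of variables and Step 3 give
$$\int_{X\cap K_v}|\operatorname{Jac}\psi|_v\,d\nu\le4^{ns}.$$
Average over $\psi$. Each tangent lattice is a direct summand of $\Lambda$, so at each point the Jacobian is a unit with probability $\prod_{i\le N}(1-q_v^{-i})>1/4$. Hence $\nu(X\cap K_v)\le4^{ns+1}$. ∎

**Lemma 4.** *For fixed $F,v,n,f$, we have $\mu_v(X\cap K_v)\to0$ as $w_v\to\infty$.*

*Proof.* Put $L^0=\perp\varpi^{-\lfloor j/2\rfloor}L_j$. It has finitely many possible isometry types, so along a subsequence we may regard it as fixed.

Formula (3) holds at every place. It shows that, relative to $L^0$, the $(i,j)$ block of an element of $K_v$ is divisible by $\varpi^{\lfloor|i-j|/2\rfloor}$. In particular $K_v\subset O(L^0)$.

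Some two successive Jordan indices differ by at least $w_v/n$. Let $\Pi\in\operatorname{End}(L^0)$ be the orthogonal projector onto the components below this gap. Then $K_v$ commutes with $\Pi$ modulo a growing power of $\varpi$. Along a subsequence, $\Pi$ converges to a self-adjoint projector $\Pi_\infty\neq0,1$. Hence the upper limit of the volumes is at most
$$\mu_v\{\gamma\in X\cap O(L^0):\gamma\Pi_\infty=\Pi_\infty\gamma\}.$$

This is zero unless a whole geometric component of $X$ commutes with $\Pi_\infty$. In that case some $\gamma\in X$ commutes with every $SO$-conjugate of $\Pi_\infty$. These conjugates and $1$ span all self-adjoint maps, since the traceless symmetric square is irreducible for $n\ge3$. Then $\gamma$ is scalar, a contradiction. ∎

## 4. The global estimate

Let $\mathbf Z=(Z_v)$ be compact open subsets of the groups $G(F_v)$, $v$ finite, with $Z_v=K_v$ for almost all $v$. Define $I(\gamma,\mathbf Z)$ as the average over $g\in G(F)\backslash G(\mathbb A)$ of
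$$\#\{\gamma'\text{ conjugate to }\gamma\text{ in }G(F):\ g_v^{-1}\gamma'g_v\in Z_v\text{ for all finite }v\}.$$
The double coset of $M$ has probability $1/(m|O(M)|)$. So $I_f=\sum I(\gamma,\mathbf K)$, summed over the $G(F)$-classes in $X(F)$, where $\mathbf K=(K_v)$.

**Lemma 5.** *There is a constant $0<\kappa\le2^n$, depending only on $f$, such that*
$$I(\gamma,\mathbf Z)=\kappa\,D^{-N/2}\omega^d\,\mathcal L\prod_{v<\infty}\frac{2^{a-1}\mu_v(\mathcal C_v\cap Z_v)}{\mathcal L_v}. \tag{5}$$

*Proof.* By the product formula, the $\beta$-measures define the Tamagawa measures on $SO(V)$ and $H^\circ$, once we insert the factors $D^{-\dim/2}$ and the convergence factors $\mathcal L_v$.

Divide the local measures on $G$ and $H$ by $2$ and $2^a$ at every place. Unitary groups, and special orthogonal groups in dimension at least two, have Tamagawa number 2 [We]. The adelic quotient of a full orthogonal group then has volume 1, or $1/2$ in dimension one.

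Thus $G(F)\backslash G(\mathbb A)$ has volume 1, and $H(F)\backslash H(\mathbb A)$ has a volume $\kappa$ as stated. Unfolding gives $\kappa$ times an integral over $H(\mathbb A)\backslash G(\mathbb A)$. By Lemma 2(b), this integral factors as in (5). ∎

As a check, take the reflections of $\mathbb Z^3$ in unit vectors. Here $\kappa=1/2$ and $\omega=4\pi$. The odd primes contribute $2/\pi$, and the prime 2 contributes $3/4$. The product is 3, as it should be.

Let $W$ be the set of places dividing $2\ell$, and let $T=\{v\notin W:w_v>0\}$. Recall that $P=(n\delta)^d$.

**Proposition 6.** *For $0<\eta\le1/4$,*
$$I_f\le2^nh_F\,D^{-N/2}\omega^d\,P^{2\eta n}\,\zeta_F(1+\eta)^{2n}\prod_{v\in W}2^n\mu_v(X\cap K_v)\prod_{v\in T}t_v, \tag{6}$$
*where $t_v=(1-1/q_v)^{-2n}(32q_v^{-w_v/8})^s$.*

*Proof.* Only classes meeting every $K_v$ contribute. We first show that at most $h_F$ of them have prescribed localizations on $W\cup T$.

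If $a\le1$, there is at most one, by Lemma 2(b) and the Hasse principle. If $a=2$, the class is determined by $\det V_1$. The ratio $u$ of two such determinants is totally positive, is a square at the dyadic places, and has even valuation everywhere. So $F(\sqrt u)/F$ is everywhere unramified. This leaves at most $h_F$ square classes.

Next we bound $\mathcal L$. Put $A_j=|D_{E_j}|/D_{E_j^+}$. By Hadamard factorization, the completed function
$$A_j^{x/2}\Bigl(\pi^{-(x+1)/2}\,\Gamma\bigl(\tfrac{x+1}2\bigr)\Bigr)^{[E_j^+:\mathbb Q]}L(x,\chi_j)$$
has logarithmic derivative $\sum_\rho\operatorname{Re}(x-\rho)^{-1}>0$ for $x\ge1$. Its gamma factor decreases on $[1,5/4]$. Hence
$$L(1,\chi_j)\le A_j^{\eta/2}\zeta_F(1+\eta)^{[E_j^+:F]}.$$

A field $F[x]/(\phi)$ has root discriminant at most $\ell\delta$. The remaining fields $E_j$, at most two, are quadratic over $F$ and unramified outside $W\cup T$. Their relative discriminants have norm at most $(8\ell)^d\prod_Tq_v$. Using (2),
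$$\prod_jA_j\le(4\ell\delta)^{nd}\prod_Tq_v^2\le P^{3n}\prod_Tq_v^2.$$

In (5), the places outside $W\cup T$ contribute at most $\zeta_F(2)^n$. At the other places use $\mathcal L_v^{-1}\le(1+1/q_v)^{n/2}$ and sum over the local classes.

A place in $W$ then contributes at most $2^n\mu_v(X\cap K_v)$. By Lemma 2(a), a place in $T$ contributes at most
$$2(1+1/q)^{n/2}\,q^\eta\,(1-1/q)^{-n}\bigl(4(w+1)q^{-w/2}\bigr)^s.$$
This is at most $t_v$, since $\eta\le ws/4$ and $w+1\le4\cdot3^{w/8}$. ∎

We record three bounds for the factors in (6). First, Lemma 3, inequality (1) and the product formula for $\Delta$ give
$$\prod_{v\in W}2^n\mu_v(X\cap K_v)\le2^{Nd}\,2^{16N|W|},\qquad|W|\le2d. \tag{7}$$

Second, $(1-1/q)^{-2n}\le e^4$ for $q\ge n$. So $t_v\le1$ when $q_v\ge\max(n,(32e^4)^8)$. At most $d$ places lie over each rational prime, and Mertens' theorem gives
$$\prod_{v\in T}\max(1,t_v)\le C^{sd}(C\log n)^{2nd}. \tag{8}$$

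Third, if every ideal class contains an integral ideal of norm at most $b_F$, then
$$h_F\le b_F^{1+\eta}\zeta_F(1+\eta). \tag{9}$$
By Minkowski, we may always take $b_F=\sqrt D$.

## 5. Large rank

To convert masses into numbers of classes we need bounds on group orders. For a finite group $\{\pm1\}\subsetneq\Gamma\subset G(F)$, let $\sigma(\Gamma)$ be the **largest** support of a basic element of $\Gamma$.

**Lemma 7.** *With $\sigma=\sigma(\Gamma)$,*
$$|\Gamma|\le\min\bigl(n!\,C^{nd\sigma},\ C^{nd\sigma^2},\ C_nd^{2n}\bigr).$$

*Proof.* Diagonalize an elementary abelian $p$-subgroup of rank $r\ge2$, and view it as a subspace of $\mathbb F_p^n$. Some $r$ coordinates can be prescribed freely. Setting $\lfloor r/2\rfloor$ of them to 0 and the others to 1 gives a basic element of support at least $\lfloor r/2\rfloor$. So every abelian $p$-subgroup has at most $r_0=2\sigma+1$ generators.

An element of prime power order $e$ has $\varphi(e)\le nd$, so $e\le2nd$. Let $e_p$ be the largest power of $p$ not exceeding $2nd$. Abelian $p$-subgroups then have order at most $e_p^{r_0}$. By Chebyshev, $\prod_pe_p\le C^{nd}$.

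A Sylow $p$-subgroup is monomial over $\mathbb C$, so it has an abelian subgroup whose index divides the $p$-part of $n!$. This gives the first bound.

A maximal abelian normal subgroup $A$ of a Sylow subgroup is self-centralizing in it. The Sylow subgroup therefore has order at most $|A||\operatorname{Aut}A|\le|A|^{1+r_0}$. This gives the second bound.

By Jordan's theorem, $\Gamma$ has an abelian subgroup of index at most $C_n$. That subgroup has at most $n$ generators, and its exponent $e$ satisfies $\sqrt{e/2}\le\varphi(e)\le n!\,d$. This gives the third bound. ∎

**Proof of Theorem B.** Fix $0<\varepsilon'<1/10$. Insert Lemma 1 and (7)–(9) into (6). Using $ns\le4N$ and $\zeta_F\le\zeta^d$, we obtain
$$I_f\le\bigl(C_\eta(\log n)^8\bigr)^{Nd}\,P^{1+8\eta N-N/2}.$$
The first factor is $P^{o(N)}$ as $n\to\infty$, uniformly in $F$ and $L$. So is the number of types in (2).

Put $N_s=s(n-s)$ for $s<n/2$, and $N_s=ns/4$ otherwise. Choosing $\eta$ small, we get for large $n$
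$$\sum_{f\text{ of support }s}I_f\le P^{-(1/2-\varepsilon')N_s}.$$

Let $h_s$ be the number of symmetric classes with $\sigma(O(M))=s$. Their mass is at most $m$ times the last sum.

- For $s<20$, the second bound of Lemma 7 gives $h_s\le mP^{-(1/2-2\varepsilon')ns}$.
- For $s\ge20$, the first bound and $n!\le P^n$ give $h_s\le mP^{n-ns/10}\le mP^{-n}$.

Therefore
$$h_1\le mP^{-(1/2-2\varepsilon')n},\qquad\sum_{s\ge2}h_s\le nmP^{-(1-4\varepsilon')n}.$$
For small $\varepsilon'$ these give the two stated bounds.

It remains to describe a group $\Gamma$ with $\sigma(\Gamma)=1$. Its basic elements are reflections up to sign. The product of two distinct reflections would have a basic power of support 2. So $\Gamma$ contains exactly one reflection $\tau$.

It follows that $\Gamma=\langle\tau\rangle\times\Gamma'$, where $\Gamma'$ fixes the root of $\tau$. The only element of prime order in $\Gamma'$ is $-\tau$. If $|\Gamma'|>2$, some element of $\Gamma'$ has square $-\tau$, and so defines a complex structure on the mirror of $\tau$. This is impossible for even $n$. ∎

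**Proof of Corollary C.** The odd unimodular lattices of rank $n$ form one genus, so Theorem B applies directly.

In the even genus, reflections correspond to pairs of roots. By Siegel's theorem, the mass-weighted average number of roots is $n/|B_{n/2}|$. A class with group $\{\pm1,\pm\tau\}$ contributes $1/2$ to each of
$$h-2m\qquad\text{and}\qquad\sum_{[M]}\frac{\#\text{roots}(M)}{|O(M)|}=\frac{nm}{|B_{n/2}|}.$$
Any other symmetric class contributes at most 2 to each, and a nonsymmetric class contributes nothing. Theorem B gives
$$h=2m+\frac{nm}{|B_{n/2}|}+O_\varepsilon\bigl(mn^{-(1-\varepsilon)n}\bigr).$$
Now use $m=\frac{|B_{n/2}|}n\prod_{j<n/2}\frac{|B_{2j}|}{4j}$ and $|B_{n/2}|=n^{(1/2+o(1))n}$. ∎

## 6. Proof of Theorem A

Take a sequence of genera with $h\to\infty$. It suffices to find a subsequence along which $h_{\rm sym}/m\to0$. By Theorem B we may assume that $n$ is fixed. By (2) and Lemma 7,
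$$h_{\rm sym}/m\le\max_M|O(M)|\cdot\sum_fI_f\le C_nd^{3n+2}\max_fI_f. \tag{10}$$
After passing to a subsequence, one of the following four cases holds.

### Case 1: $\delta\to\infty$

Take $\eta=1/(10n)$. Since $N\ge2$, Lemma 1 and (6)–(9) give $I_f\le(C_n\delta^{-1/4})^d$. Now apply (10).

### Case 2: $\delta$ and $d$ are bounded

For $F=\mathbb Q$ this is Biermann's case. By Hermite's theorem we may fix $F$, and then there are finitely many types.

Suppose that $\prod q_v^{w_v}$ were bounded. We could scale the lattices to be integral with bounded volume. Reduction theory would then leave finitely many classes, contrary to $h\to\infty$.

So, along a subsequence, either $w_v\to\infty$ at a fixed place, or $w_v>0$ at places with $q_v\to\infty$. By Lemma 4 or the definition of $t_v$, one local factor in (6) tends to zero. The product of the others is bounded, by Lemma 3 and (8). Hence $I_f\to0$.

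### Case 3: $\delta$ is bounded, $d\to\infty$, and each prime has $o(d)$ places above it

By (2), $\ell$ is bounded, so $|W|=o(d)$. The factors $t_v$ are bounded, and exceed 1 only for bounded $q_v$. So $\prod_Tt_v\le e^{o(d)}$. For fixed $\eta$, dominated convergence in the Euler product gives $\zeta_F(1+\eta)=e^{o(d)}$.

We use Zimmert's theorem ([Zi]; see also [Od]):

> In a totally real field of sufficiently large degree $d$, every ideal class contains an integral ideal of norm at most $50.7^{-d/2}\sqrt D$.

Thus $\delta\ge50.7$, and we may take $b_F=(\delta/50.7)^{d/2}$. By Lemma 1,
$$2^{Nd}\omega^dD^{-N/2}\le(16\pi/\delta)^{Nd/2}.$$
Hence (6), (7) and (9) give
$$I_f^{1/d}\le(1+o(1))\,C_0^{\eta}\Bigl(\frac{16\pi}\delta\Bigr)^{N/2}\Bigl(\frac\delta{50.7}\Bigr)^{1/2}\le(1+o(1))\,C_0^\eta\,\frac{16\pi}{50.7},$$
where $C_0$ depends only on $n$ and the bound for $\delta$.

Since $16\pi<50.3$, a small fixed $\eta$ makes $I_f$ exponentially small in $d$. Now apply (10).

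### Case 4: $d\to\infty$, and some fixed prime $p$ has $\gg d$ places above it

At least half of these places have bounded local degree. There are finitely many extensions of $\mathbb Q_p$ of bounded degree, and finitely many quadratic spaces of dimension $n$ over each. So we may fix a local field $k$, a quadratic space $U$ over $k$, and $c>0$, such that
$$(F_v,V_v)\cong(k,U)$$
for all $v$ in a set $\Sigma$ of at least $cd$ places. Choose distinct $v_1,v_2\in\Sigma$.

The groups $O(M)$ embed in $GL_n(\mathcal O_k)$, so their orders are bounded. By (10), it suffices to prove that $\sum_\gamma I(\gamma,\mathbf K)\to0$, where the sum runs over all basic classes.

An orthogonal group over $k$ has finitely many classes of elements of finite order. Indeed, there are finitely many possible characteristic polynomials, and finitely many quadratic and Hermitian spaces for each.

**Step 1: transfer to a space isotropic at $v_1$ and $v_2$.** We construct a totally positive space $V'$, and for each basic class $\gamma$ an element $\gamma'\in O(V')$, with three properties:

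- $V'_{v_1}\cong V'_{v_2}\cong U'$ for a fixed isotropic space $U'$;
- $(V',\gamma')\cong(V,\gamma)$ at every other place;
- $\gamma'$ has the same type and the same characters $\chi_j$ as $\gamma$.

If $U$ is isotropic, take $(V',\gamma')=(V,\gamma)$.

Otherwise $n\le4$. The space $V$ has an orthogonal summand that is a Hermitian line over a CM field $E\supset F$, on which $\gamma$ acts by a scalar of $E$. If $\gamma^2=1$, take a plane inside an eigenspace.

Choose a place $u_i$ of $E^+$ over each $v_i$. It does not split in $E$, since $U$ is anisotropic. By [OM, 71:19], some $z\in E^+$ fails to be a local norm from $E$ exactly at $u_1$ and $u_2$. In particular $z$ is totally positive. Multiply the Hermitian form on the line by $z$.

This changes nothing outside $v_1,v_2$. At these two places it preserves the determinant of the quadratic space and changes its Hasse invariant, by a theorem of Milnor ([Mi]; see [BF, Theorem 7.2]). The new local space $U'$ is therefore isotropic. By Hasse–Minkowski, the new global space $V'$ does not depend on $\gamma$.

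By the Hasse principle and the finiteness of local classes, the map $\gamma\mapsto\gamma'$ on classes has bounded fibres.

Choose a lattice $L'$ on $V'$ that is isometric to $L$ at the places other than $v_1,v_2$. For a compact open set $Z\subset O(U')$, let $\mathbf Z$ equal $Z$ at $v_1,v_2$ and $O(L'_v)$ elsewhere. Let $\mu(Z)_{\min}$ be the least value of $\mu(\mathcal C'\cap Z)$ over the finitely many noncentral classes $\mathcal C'$ of finite order in $O(U')$.

The expressions (5) for $I(\gamma,\mathbf K)$ and $I(\gamma',\mathbf Z)$ differ only at $v_1$ and $v_2$. Lemma 3 bounds the factors of the first at these places. Thus
$$\mu(Z)_{\min}^2\sum_\gamma I(\gamma,\mathbf K)\le C_{k,n}\sum_{\gamma'}I(\gamma',\mathbf Z), \tag{11}$$
where the sum on the right runs over distinct classes.

**Step 2: for large $d$, the right side of (11) is bounded independently of $Z$.** Choose $J$ with $p^{Jc}>2n$, and put $R=|GL_n(\mathcal O_k/p^J)|$. For an adelic element $g$, let $\Phi$ be the set of $y\in O(V')$ with $g_v^{-1}yg_v\in Z_v$ at all finite places.

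Take $y_1,y_2\in\Phi$, and put $y=y_1y_2^{-1}$ and $\alpha=n-\operatorname{tr}(y^R)\in F$. Then:

- $|\alpha|_v\le2n$ at the real places;
- $|\alpha|_v\le p^{-J}$ on $\Sigma\setminus\{v_1,v_2\}$, because $y^R\equiv1\pmod{p^J}$ on a lattice there;
- $|\alpha|_v\le C_{Z,R}$ at $v_1$ and $v_2$;
- $|\alpha|_v\le1$ elsewhere.

The product of these bounds is at most $(2n)^dp^{-J(cd-2)}C_{Z,R}^2$. This is less than 1 when $d$ is large in terms of $Z$. Then $\alpha=0$, and definiteness gives $y^R=1$.

So the positive definite form $\operatorname{tr}(y_1y_2^*)$ takes at most $R^n$ values on $\Phi\times\Phi$. An element of $\Phi$ is determined by its pairings with a basis of the span of $\Phi$, and such a basis can be chosen inside $\Phi$. Hence $|\Phi|\le R^{n^3}$. Averaging over $g$ gives
$$\sum_{\gamma'}I(\gamma',\mathbf Z)\le R^{n^3}.$$

**Step 3: every class $\mathcal C'$ has infinite volume.** Suppose that one has finite volume. For a hyperbolic pair $x,x'\in U'$, let $t$ multiply $x$ by $\varpi$, multiply $x'$ by $\varpi^{-1}$, and fix their orthogonal complement.

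By Poincaré recurrence, almost every $y\in\mathcal C'$ is recurrent under conjugation by $t$. This conjugation is diagonalizable on $\operatorname{End}(U')$, with eigenvalues that are powers of $\varpi$. So recurrent points are fixed. Since the measure has full support, every $y\in\mathcal C'$ commutes with $t$, and so preserves the line $kx$.

Thus $y$ preserves every isotropic line. Isotropic vectors are Zariski dense in an irreducible quadric that spans $U'$, so they all lie in one eigenspace of $y$. Then $y$ is scalar, a contradiction.

By Step 3, $\mu(Z)_{\min}$ can be made arbitrarily large. Step 2 and (11) now give $\sum_\gamma I(\gamma,\mathbf K)\to0$. This settles Case 4 and proves Theorem A. ∎
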